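\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

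\begin{document}
\title[Doubly transitive groups of diffeomorphisms]{Doubly transitive groups of diffeomorphisms of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold, and $G$ a closed subgroup of its group of smooth diffeomorphisms which is doubly transitive and contains a nontrivial flow. In this paper all such groups are classified. More precisely, either $G$ is a finite-dimensional Lie group, or $G$ contains $\Diff_0(M)$, or $G$ preserves a conformal volume, conformal symplectic or contact structure and contains all exact isotopies of that structure. The group is not assumed to be defined by differential equations. As an application, any family of Hamiltonian flows that can steer pairs of points generates a dense subgroup of the Hamiltonian group. The proof rests on elements of the enveloping algebra that act on tensor modules as operators of order zero.
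\end{abstract}

\vskip 10pt \noindent {\em Keywords:} Diffeomorphism group, doubly transitive group, Lie algebra of Cartan type, tensor module, controllability.

\vskip 5pt \noindent {\em 2020 Math. Subj. Class.:} 58D05, 17B66, 57S05, 93B05

\section{Introduction}

Throughout, $M$ is a connected compact smooth manifold without boundary, of dimension $n\ge1$. We write $\Diff(M)$ for its diffeomorphism group, $\Diff_0(M)$ for the identity component, $\Vect(M)$ for the Lie algebra of vector fields, and $\Gamma(E)$ for the smooth sections of a bundle $E$. All of these carry the $C^\infty$ topology. Vector spaces are real unless they are explicitly complexified. A group of diffeomorphisms is \emph{doubly transitive} if it is transitive on ordered pairs of distinct points.

Classifying transformation groups with strong transitivity properties is one of the oldest themes of Lie theory, and two cases are well understood. Tits \cite{Ti} determined the doubly transitive Lie groups, see also \cite{Kr}. On compact manifolds they are essentially the projective groups and the groups of real rank one acting on spheres. Cartan \cite{Ca} found the primitive infinite pseudogroups, and his list was proved in modern form in \cite{SS,Gu,Sh,MT}. Apart from complex analogues, it consists of the general, volume preserving, symplectic and contact series. Cartan's theorem, however, is about Taylor series at one point. It identifies a global group only if that group is already known to consist of all solutions of some differential equations. This leaves the global problem: \emph{which closed subgroups of $\Diff(M)$ are doubly transitive?} The obstacle is localization. A group generated by two analytic flows, for example, has no nontrivial element with small support, and it is not clear that its closure has one.

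Several parts of this problem have been studied. Ghys \cite{Gh} asked for the closed transitive groups of homeomorphisms of the circle, and Giblin and Markovic \cite{GM} classified those that contain a nonconstant path. On the $2$-sphere, Kwakkel and Tal \cite{KT} studied closed groups containing the rotations, and Lakatos and Tal \cite{LT} proved that proper extensions of the M\"obius group by diffeomorphisms are $4$-transitive. Omori \cite{Om} treated primitive groups within his class of infinite-dimensional Lie groups. Gromov's maximality theorem \cite[3.4.4]{Gr} concerns groups that already contain the symplectic group. In control theory one asks when a family of flows generates a dense subgroup of $\Diff_0(M)$. Agrachev and Caponigro \cite{AC} handled transitive families closed under multiplication by functions, and Agrachev and Sarychev \cite{AS} obtained approximate controllability by assuming an approximation property of the Lie algebra. We know of no earlier classification in any dimension $n\ge2$.

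In the present paper we solve the problem, in every dimension, for closed subgroups that contain a nontrivial flow. The main idea comes from Dubsky, Guo, Yao and Zhao \cite{DGYZ}, who studied divergence zero vector fields on a torus. They found elements of the enveloping algebra that act on nonminuscule tensor modules as operators of order zero. Submodules then become modules over an algebra of functions, and a density theorem finishes the argument. They extract these elements from products of the fields $x^r\sum u_i\p_i$, which depend polynomially on $r$ up to the factor $x^r$. An unknown Lie algebra has no such family, so we obtain operators of order zero by alternation. This device is due to Razmyslov \cite{Ra}, who used it to recover functions from the Lie algebra of all vector fields. Multiplication operators in the image of an enveloping algebra also play a central role in \cite{FKK}.

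The paper has three further sections. In Section 2 we attach a formal Lie algebra to $G$, show that it is on Cartan's list if it is infinite-dimensional, and construct the invariant geometric structure. In Section 3 we construct operators of order zero for all four series at once (Theorem \ref{zero}). In Section 4 we use them to localize (Proposition \ref{local}). This gives the classification (Theorem \ref{main}) and criteria for density (Corollary \ref{control}).

The hypothesis that $G$ contains a flow is the smooth counterpart of the hypothesis in \cite{GM}, and it is automatic in the applications to control. We do not remove it, and we do not treat noncompact manifolds.

\section{Lie algebras from doubly transitive groups}

\subsection{The Lie algebras $W_n$, $S_n$, $H_n$ and $K_n$}

Let $W_n$ be the Lie algebra of formal vector fields on $\R^n$. Its subalgebras $S_n$ $(n\ge3)$, $H_n$ $(n=2m\ge 2)$ and $K_n$ $(n=2m+1\ge3)$ consist of the fields preserving the standard volume form, symplectic form and contact distribution, respectively. Elements of $H_n$ are written as series in $p_1,q_1,\dots,p_m,q_m$ modulo constants, with the Poisson bracket $\{p_i,q_j\}=\delta_{ij}$. Elements of $K_n$ are written as series in $p_i,q_i,z$, with
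$$[f,g]=\{f,g\}+(2f-\mathsf{E}f)\p_zg-(2g-\mathsf{E}g)\p_zf,\qquad \mathsf{E}=\sum_i(p_i\p_{p_i}+q_i\p_{q_i}).$$
These four algebras are simple. They are graded by giving degree $2$ to $z$ and degree $1$ to every other coordinate. Each has the following property.
\begin{equation}\label{lead}
\begin{gathered}
\text{For generic linear forms $\ell$ and all $k\ge1$, some element has}\\
\text{lowest order term $\ell^kv$, with $v\neq0$ a constant vector.}
\end{gathered}
\end{equation}
For $W_n$ and $S_n$ take $\ell^kv$ itself, with $\ell(v)=0$ in the case of $S_n$. For $H_n$ and $K_n$ take the field with Hamiltonian $\ell^{k+1}$. The complex analogues have the same property.

A \emph{primitive pair} is a linearly compact Lie algebra together with an open maximal subalgebra that contains no nonzero ideal. We recall the real form of Cartan's classification \cite{Gu,Sh,MT}.

\begin{theorem}\label{cartan}
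Every infinite-dimensional primitive pair $(\s,\s^0)$ is isomorphic to one of the following algebras of formal vector fields, with $\s^0$ the fields vanishing at the origin:
\begin{itemize}
\item[(a)] $W_n$, $S_n$, $H_n$, $K_n$, or $S_n$ or $H_n$ extended by the Euler field;
\item[(b)] the holomorphic analogue of $W$, $S$, $H$ or $K$, where $S$ and $H$ may be extended by a real space of complex multiples of the Euler field.
\end{itemize}
The closure $\s'$ of $[\s,\s]$ is the corresponding simple algebra. It has finite codimension and lies in every nonzero closed ideal.
\end{theorem}

\begin{lemma}\label{unique}
For $(\s,\s^0)$ as in Theorem \ref{cartan}, every open subalgebra $\fp$ that contains no nonzero ideal lies in $\s^0$.
\end{lemma}

\begin{proof}
Put $\fp^0=\fp$ and $\fp^{j+1}=\{Y\in\fp^j\mid[\s,Y]\subseteq\fp^j\}$. These subspaces are open and $\fp$-stable, and their intersection is zero. By linear compactness some $\fp^j$ lies in $\s^0$. Suppose that $X\in\fp$ and $X(0)\ne0$. By \eqref{lead}, some $Y\in\fp^j$ has lowest term $\ell^kv$ with $\ell(X(0))\ne0$. Then $(\ad X)^kY\in\fp^j$ does not vanish at the origin, a contradiction.
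\end{proof}

\subsection{The Lie algebra of $G$}

From now on $G\subseteq\Diff(M)$ is a closed doubly transitive subgroup containing a nontrivial flow. Let
$$\g=\{X\in\Vect(M)\mid\exp(tX)\in G\text{ for all }t\in\R\}.$$
This set is closed and $G$-invariant, and by Trotter's formula it is a vector space. Differentiating $\exp(tX)^*Y$ shows that it is a Lie algebra. By transitivity of $G$, the $k$-jets of elements of $\g$ form a vector subbundle $J^k$ of $J^kTM$.

The distribution $J^0$ is nonzero, involutive and $G$-invariant. Its leaf through a point $x$ is invariant under the stabilizer $G_x$, so it is all of $M$. Hence $J^0=TM$, and products of $n$ flows give smooth local sections of the map $G\to M$, $g\mapsto gx$. In particular, a $G_x$-fixed point in the fibre of a natural bundle extends to a \emph{smooth} invariant section.

Fix $x\in M$. Let $\s$ be the closure of the algebra of Taylor series at $x$ of elements of $\g$, and let $\s^0$ consist of the series vanishing at $x$. The group $G_x$ acts on the pair $(\s,\s^0)$.

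\begin{lemma}\label{finite}
If $\dim\s<\infty$, then $G$ is a second countable Lie group acting smoothly, with Lie algebra $\g$.
\end{lemma}

\begin{proof}
For large $k$ the map $J^{k+1}\to J^k$ is bijective. So the $k$-jet of any $Y\in\g$ satisfies a fixed linear differential equation along each curve, and $\dim\g<\infty$. The flows of $\g$ generate a connected Lie group $G^\circ$, which is transitive. The normalizer of $G^\circ$ in $\Diff(M)$ is a second countable Lie group, because its stabilizer at $x$ is the group of automorphisms of $G^\circ$ preserving $G^\circ_x$. Finally, $G$ is a closed subgroup of this normalizer.
\end{proof}

\begin{lemma}\label{web}
There is no nonempty finite $G_x$-invariant set of subalgebras $\fp$ with $\s^0\subsetneq\fp\subsetneq\s$.
\end{lemma}

\begin{proof}
Suppose there is one. Transporting the subspaces $\fp/\s^0\subset T_xM$ by $G$, we get a finite covering $\widehat M\to M$ inside the Grassmann bundle. Each local sheet is a $\g$-invariant distribution $\Delta$.

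Let $X,Y\in\g$ have values in $\Delta_x$, and let $X',Y'$ be sections of $\Delta$ with the same values at $x$. Expanding $[X-X',Y-Y'](x)=0$ gives
$$[X',Y'](x)\equiv-[X,Y](x)\equiv0\pmod{\Delta_x}.$$
By homogeneity all sheets are involutive, so $\widehat M$ carries a $G$-invariant foliation. The leaves through the points above $x$ project onto a $G_x$-invariant subset of $M$ which has measure zero and is larger than $\{x\}$. This contradicts double transitivity.
\end{proof}

\begin{proposition}\label{type}
If $\dim\s=\infty$, then $(\s,\s^0)$ is one of the pairs in Theorem \ref{cartan}(a).
\end{proposition}

\begin{proof}
Consider the maximal subalgebras $\fp\supseteq\s^0$, and let $\fc(\fp)$ be the largest ideal in $\fp$. Their intersection is $G_x$-invariant, so it equals $\s^0$ by Lemma \ref{web}. Hence $\s^0=\fp_1\cap\dots\cap\fp_l$ for finitely many of them, and the ideals $\fc_i=\fc(\fp_i)$ have zero intersection. It follows that the set $\Pi$ of those $\fp$ with $\dim\s/\fc(\fp)=\infty$ is nonempty.

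Let $\fp\in\Pi$ and $\fc=\fc(\fp)$. We have $[\fc_1,[\fc_2,\dots,\fc_l]]=0$, while every nonzero closed ideal of $\s/\fc$ contains the same nonabelian simple ideal. So $\fc_i\subseteq\fc$ for some $i$. Proper quotients of $\s/\fc_i$ are finite-dimensional, so $\fc_i=\fc$, and Lemma \ref{unique} gives $\fp=\fp_i$. Thus $\Pi$ is finite. By Lemma \ref{web} we get $\Pi=\{\s^0\}$, and the pair $(\s,\s^0)$ is primitive.

In case (b) of Theorem \ref{cartan}, $\s^0$ acts on $T_xM$ by complex linear maps, and none of these has real rank one. The operator $Y\mapsto j^1Y\bmod J^1$ then has injective symbol. Its kernel contains $\g$ and is finite-dimensional, since $M$ is compact. So case (b) does not occur.
\end{proof}

Until Theorem \ref{main} we assume that $\dim\s=\infty$. We say that $G$ has \emph{type} $W$, $S$, $H$ or $K$ according to $\s'$. We write $\ft=\bigoplus_j\ft_j$ for the graded Lie algebra of polynomial elements of $\s'$, and $\g'=[\g,\g]$. The Taylor series of elements of $\g'$ form a dense subalgebra of $\s'$.

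\subsection{Geometric structures and tensor modules}

A \emph{conformal volume structure} $(n\ge3)$ is a flat connection on $\Lambda=\bigwedge^nT^*M$. A \emph{conformal symplectic structure} is a line subbundle $\Lambda\subseteq\bigwedge^2T^*M$ with a flat connection whose nonzero local parallel sections are symplectic forms. When the holonomy is trivial, these are ordinary volume and symplectic forms up to a constant factor. A \emph{contact structure} $(n\ge3)$ is a maximally nonintegrable hyperplane field $\xi$, and we put $\nu=TM/\xi$.

\begin{proposition}\label{structure}
In types $S$, $H$ and $K$, the group $G$ preserves a unique conformal volume, conformal symplectic or contact structure, respectively. Its Taylor series at $x$ is the standard structure.
\end{proposition}

\begin{proof}
In type $H$, $\s^0$ preserves a unique line in $\bigwedge^2T_x^*M$. In type $K$ it preserves a unique hyperplane in $T_xM$. These are fixed by $G_x$, so they extend to invariant subbundles $\Lambda$ and $\xi$.

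In types $S$ and $H$, the standard formal connection on $\Lambda$ gives a point fixed by $\s^0$ in the fibre of the affine bundle of connections. This point is unique because $\s^0$ fixes no nonzero covector. So it extends to an invariant connection.

Since $\s$ is transitive, an $\s$-invariant formal section is determined by its value at the origin. The Taylor series of our invariant objects are therefore the standard ones. Flatness, closedness of parallel forms and the contact condition thus hold at $x$, and hence everywhere.
\end{proof}

In each type we define a bundle $P$ and a $G$-equivariant differential operator $\Gamma(P)\to\Vect(M)$, $\beta\mapsto X_\beta$. Here $\omega$ is any nonzero local parallel section of $\Lambda$.
\begin{itemize}
\item Type $W$: $P=TM$ and $X_\beta=\beta$.
\item Type $S$: $P=\bigwedge^2TM$ and $\iota_{X_\beta}\omega=d(\iota_\beta\omega)$.
\item Type $H$: $P=\Lambda^*$ and $\iota_{X_\beta}\omega=d\langle\beta,\omega\rangle$.
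\item Type $K$: $P=\nu$ and $X_\beta$ is the contact field with image $\beta$ in $\nu$.
\end{itemize}
The fields $X_\beta$ are called \emph{exact}, and $\fe$ denotes the space of all of them. Their Taylor series lie in $\s'$. Hence every finite jet of an exact field, at any point, is the jet of an element of $\g$.

An \emph{irreducible tensor bundle} is a bundle associated with an irreducible rational representation of $GL(T_xM)$ in types $W$ and $S$, of the conformal symplectic group of $T_xM$ in type $H$, and of that of $\xi_x$ in type $K$. Its sections form a $\g$-module under the Lie derivative $\Lie$. On its fibre at $x$, the algebra $\ft_{>0}$ acts trivially and $\ft_0$ acts absolutely irreducibly. Each bundle $S^jTM$ or $S^jTM\otimes\End TM$ has a $G$-invariant filtration whose quotients are irreducible tensor bundles. We put
$$E(k)=S^kTM\ \text{ in types }W,S,H,\qquad E(k)=\nu^{\otimes k}\ \text{ in type }K.$$
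This is an irreducible tensor bundle and a quotient of $S^kTM$.

\section{Operators of order zero on tensor modules}

In this section we construct a noncommutative polynomial whose values on $\g'$ act on tensor modules by bundle endomorphisms.

Let $\fh\subseteq\ft_0$ be the subalgebra of diagonal linear fields, with basis $h_1,\dots,h_\rho$. Let $\T$ be the complex torus of diagonal linear maps that normalize $\ft_\C$. It contains the grading, and its zero weight space is $\fh_\C$. We choose the following \emph{clusters} of $\T$-weight vectors in $\ft$:
$$\begin{array}{ll}
W:&\{\p_i,\ x_i^2\p_i\}\quad(1\le i\le n);\\[2pt]
S:&\{\p_i,\ x_i^2\p_i-2x_ix_{i+1}\p_{i+1}\}\quad(i\in\mathbb{Z}/n);\\[2pt]
H:&\{p_i,\ p_iq_i^2\},\ \{q_i,\ p_i^2q_i\}\quad(1\le i\le m);\\[2pt]
K:&\{1,zp_1,zq_1\},\ \{p_1,q_1,p_1^3,q_1^3\},\ \{p_i,zq_i\},\ \{q_i,zp_i\}\quad(2\le i\le m).
\end{array}$$
In every type, each pair of opposite root vectors of $\ft_0$ is also a cluster. Let $e_1,\dots,e_{N-\rho}$ be all the vectors in the clusters, with $e_1=\p_1,\p_1,p_1,1$ in the four types. Let $\Gamma_1$ be the cluster of $e_1$, and let $V$ be the space with basis $\mathbf v=(e_1,\dots,e_{N-\rho},h_1,\dots,h_\rho)$.

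The list shows that $\ft_{\le0}\subset V\subseteq\ft_{\le1}$, that the $e_a$ have distinct nonzero $\T$-weights, and that the weights in each cluster add up to zero. In particular, the degrees of the vectors in $\mathbf v$ add up to zero. Since $V$ is spanned by $N$ vectors of the lowest possible degrees, we obtain:
\begin{equation}\label{degree}
\begin{gathered}
\text{The degrees of any $N$ linearly independent homogeneous}\\
\text{elements of $\ft$ have nonnegative sum.}
\end{gathered}
\end{equation}

The members of each cluster $\Gamma$ can be bracketed, using each once, to give a nonzero element $h_\Gamma\in\fh$. For a pair we take its bracket. For the two remaining clusters we take
$$[[1,zp_1],zq_1]=2(z+p_1q_1),\qquad[[q_1,p_1^3],[p_1,q_1^3]]=-36\,p_1q_1.$$
Let $\chi\in\fh^*$ be the weight of $e_1$, extended to $\ft$ by zero on the other $\T$-weight spaces. In all four types $\chi(h_{\Gamma_1})\ne0$. For a suitable choice of positive roots, the fibre of $E(k)$ has highest weight $k\chi$.

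\begin{lemma}\label{word}
There is a multilinear Lie monomial $w$ in $N$ variables such that
$$\sum_{\sigma}\sgn(\sigma)\,\chi\big(w(e_1,\dots,e_{N-\rho},h_{\sigma(1)},\dots,h_{\sigma(\rho)})\big)\ne0,$$
where $\sigma$ runs over the permutations of $\{1,\dots,\rho\}$.
\end{lemma}

\begin{proof}
We start with the monomial that defines $h_{\Gamma_1}$. Suppose that a letter $e_a$ of $\fh$-weight $\alpha$ occurs in the current monomial, and that $\Gamma$ is an unused cluster with $\alpha(h_\Gamma)\ne0$. We then replace $e_a$ by $[h_\Gamma,e_a]$, with $h_\Gamma$ written out as a monomial. This multiplies the value by $\alpha(h_\Gamma)$.

All clusters can be attached in this way. Indeed, $\Gamma_1$ contains a vector of degree $\pm1$. Its weight is nonzero on the centre of $\ft_0$, if there is one, and on some coroot, if there are roots. The root system of $\ft_0$ is irreducible or empty, so all pairs of root vectors can be attached one after another. The weights that now occur span $\fh^*$, so every remaining cluster can be attached as well.

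Finally, choose letters $e_{a_1},\dots,e_{a_\rho}$ whose weights $\alpha_1,\dots,\alpha_\rho$ form a basis of $\fh^*$. Replace $e_{a_i}$ by $[y_i,e_{a_i}]$, where $y_i$ is a new variable. For the resulting monomial, the sum in the lemma is a nonzero multiple of $\chi(h_{\Gamma_1})\det(\alpha_i(h_j))$.
\end{proof}

\begin{lemma}\label{poly}
For some $l\ge1$ there is a multilinear associative polynomial $Z$ in $l$ blocks of $N$ variables, alternating in each block, with the following property. The element $u=Z(\mathbf v;\dots;\mathbf v)\in U(\ft)$ has filtration degree at most $l$, and its symbol $\bar u\in S^l(\ft)$ satisfies $\bar u(\chi)\ne0$.
\end{lemma}

\begin{proof}
Consider the tensor $\Phi=\chi\circ w\in(V_\C^*)^{\otimes N}$. The torus $\T$ acts on $V_\C$ with determinant one and fixes $\Phi$. Its centralizer $L$ in $SL(V_\C)$ consists of the maps that rescale each $e_a$ and preserve $\fh_\C$. The sum in Lemma \ref{word} is the value at $\Phi$ of an $L$-invariant linear function. Hence $0\notin\overline{L\Phi}$.

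It follows that some homogeneous $SL(V_\C)$-invariant of degree $l\ge1$ is nonzero at $\Phi$. This is an instance of Luna's criterion \cite{Lu}, and we recall the argument. Choose a Hermitian form for which $\mathbf v$ is orthonormal, and let $\Psi\ne0$ be a vector of minimal length in $\overline{L\Phi}$. Since $\Psi$ is fixed by $\T$, its moment map for $SL(V_\C)$ lies in the Lie algebra of $L$. By minimality it is also orthogonal to that Lie algebra, so it vanishes. By \cite{KN} the $SL(V_\C)$-orbit of $\Psi$ is closed. So a homogeneous invariant of positive degree is nonzero at $\Psi$, and therefore at $\Phi$.

By the first fundamental theorem for $SL(V_\C)$, we may take this invariant to be a contraction of $\Phi^{\otimes l}$ with $l$ copies of the top exterior product of $\mathbf v$. Such a contraction divides the $Nl$ arguments into $l$ blocks of size $N$. Multiply $l$ copies of $w$ in disjoint sets of variables, and alternate over each of these blocks. Call the result $Z$. Then $u$ is a combination of products of $l$ elements of $\ft$, and $\bar u(\chi)$ is the value of the contraction.
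\end{proof}

For a tuple $\mathbf X=(X_1,\dots,X_{Nl})$ in $\g'$, we write $Z_{\mathbf X}=Z(\Lie_{X_1},\dots,\Lie_{X_{Nl}})$. The next theorem is the counterpart, for $\g$, of Claim 1 in the proof of \cite[Theorem 3.3]{DGYZ}.

\begin{theorem}\label{zero}
The following hold.
\begin{itemize}
\item[(a)] On the sections of any irreducible tensor bundle, every $Z_{\mathbf X}$ has order zero.
\item[(b)] For all large $k$ there is a tuple $\mathbf X$ such that the endomorphism $Z_{\mathbf X}$ of $E(k)$ vanishes at $x$ but not identically.
\end{itemize}
\end{theorem}

\begin{proof}
(a) By homogeneity it suffices to show that $(Z_{\mathbf X}\sigma)(x)$ depends only on $\sigma(x)$. Expanding Taylor series, we may replace the $X_i$ by homogeneous elements of $\ft$. If the resulting element $u'\in U(\ft)$ is nonzero, then each block is linearly independent. So $\deg u'\ge0$ by \eqref{degree}.

Now write $u'$ in a PBW basis adapted to $U(\ft)=U(\ft_{>0})U(\ft_0)U(\ft_{<0})$. A monomial with a factor from $\ft_{>0}$ contributes nothing to the value at $x$. Every other monomial has degree at most zero, so it has degree zero and lies in $U(\ft_0)$. Such a monomial acts through the fibre at $x$.

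(b) Let $u$ be as in Lemma \ref{poly}. It has weight zero. Refine the above ordering by putting the negative root vectors of $\ft_0$ before $\fh$ and the positive ones after it. Then $u$ acts on the highest weight vector of $E(k)_x$ by the value at $k\chi$ of its $U(\fh)$-component. This value is
$$k^l\,\bar u(\chi)+O(k^{l-1}),$$
which is nonzero for large $k$. Every jet of an element of $\ft$ is attained in $\g'$. Hence $Z_{\mathbf X}(x)\ne0$ on $E(k)$ for some $\mathbf X$.

Suppose that (b) fails for such a $k$. Consider the set of $X_1\in\g'$ such that $Z_{\mathbf X}=0$ on $E(k)$ for all choices of the other arguments. It is an ideal of $\g'$, by the Leibniz rule for $[\Lie_Y,Z_{\mathbf X}]$. By our supposition it contains every $X_1$ that vanishes to sufficiently high order at $x$. Since $\s'$ is simple, the Taylor series of this ideal are dense in $\s'$. Then $Z_{\mathbf X}(x)=0$ for all $\mathbf X$, a contradiction.
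\end{proof}

\begin{remark}
We cannot simply apply Theorem \ref{zero} to the module $\g$. In types $S$ and $H$ the exact fields come from minuscule modules in the sense of \cite{DGYZ}, and they are not stable under multiplication by functions. We shall apply it to the differential operators that preserve $\g$, whose symbols lie in the larger modules $\Gamma(E(k))$.
\end{remark}

\section{Localization and classification}

In this section we prove that $\fe\subseteq\g$ and deduce the classification.

Fix $k\ge1$ as in Theorem \ref{zero}(b). Let $\E$ be the bundle whose sections are the differential operators $\Vect(M)\to\Vect(M)$ of order at most $k$ with scalar principal symbol. The group $G$ acts on $\Gamma(\E)$ by conjugation, and $\Lie_XA=[\ad X,A]$. Refining the filtration by order, we get $G$-invariant subbundles
$$0=\E_0\subset\E_1\subset\dots\subset\E_s=\E$$
such that each $E_j=\E_j/\E_{j-1}$ is an irreducible tensor bundle and $E_s=E(k)$. Put
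$$\Q=\{A\in\Gamma(\E)\mid A\g\subseteq\g\}.$$
This subspace is closed, $G$-invariant, and stable under $\Lie_X$ for $X\in\g$.

A differential operator $a$ on $\Gamma(\E)$ is called \emph{triangular} if it preserves every $\Gamma(\E_j)$ and induces an operator $a^{[j]}$ of order zero on every $\Gamma(E_j)$. Let $R$ be the algebra of triangular operators that preserve $\Q$. It is unital and $G$-invariant, and it contains every $Z_{\mathbf X}$ by Theorem \ref{zero}(a).

\begin{lemma}\label{simple}
For $y\in M$, the algebra $B_{j,y}=\{a^{[j]}(y)\mid a\in R\}$ is central simple. Its degree $r_j$ does not depend on $y$.
\end{lemma}

\begin{proof}
We have $[\Lie_X,R]\subseteq R$ for $X\in\g$. So the fields in $\g$ that vanish at $y$ act by derivations on $B=B_{j,y}\otimes\C$, and they act irreducibly on the complexified fibre of $E_j$. The radical of $B$ is stable under derivations. Its product with the fibre is therefore a proper submodule, so the radical is zero. Derivations of a semisimple algebra kill its centre, so the centre consists of scalars by Schur's lemma. The last statement follows from transitivity of $G$.
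\end{proof}

For each $r\ge1$ there is a multilinear \emph{central polynomial} $c_r$ with rational coefficients \cite{Fo,Ra}. On a central simple algebra of degree $r$ its values are scalars, not all zero. On central simple algebras of smaller degree it vanishes. We take $c_1(a)=a$.

\begin{proposition}\label{embed}
There are an idempotent $\eps\in R$, elements $a_1,\dots,a_d\in\eps R\eps$, and an embedding $\phi=(\phi_1,\dots,\phi_d):M\to\R^d$ such that $\eps^{[s]}=1$ and $a_i^{[j]}=\phi_i\,\eps^{[j]}$ for all $i$ and $j$.
\end{proposition}

\begin{proof}
Call $J\subseteq\{1,\dots,s\}$ \emph{admissible} if $s\in J$ and there is an idempotent $\eps\in R$ with $\eps^{[j]}=1$ for $j\in J$ and $\eps^{[j]}=0$ for $j\notin J$. The whole set is admissible. Choose a minimal admissible set $J$ with idempotent $\eps$, and put $r=\max_{j\in J}r_j$.

Each value $a$ of $c_r$ on $R$ defines a real function $(j,y)\mapsto a^{[j]}(y)$ on $J\times M$. Let $C$ be the unital algebra generated by these functions. It is $G$-invariant. Every member of $C$ is given by the diagonal entries of an element of $\eps R\eps$, whose entries outside $J$ are zero.

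\smallskip
\noindent{\bf Claim 1.} The functions in $C$ do not depend on $j\in J$.
\smallskip

Write $(j,y)\sim(j',y')$ if no function in $C$ separates these points. Let $J'$ be the set of $j\in J$ such that $(j,y)\sim(s,y)$ for all $y$. Suppose that $(j,y)\sim(s,y')$ for some $y,y'$. If $y=y'$, then $j\in J'$ by transitivity. If $y\ne y'$, then the same relation holds for all pairs of distinct points, and by continuity $j\in J'$ again.

By the Stone--Weierstrass theorem, some function in $C$ is within $1/4$ of the indicator function of $J'\times M$. Let $a\in\eps R\eps$ be a corresponding operator. After splitting the filtration we can write $a=a_0+a_+$, where $a_0$ multiplies each $E_j$ by a real function and $a_+$ lowers the filtration. For $\zeta\in\C$ outside the ranges of these functions,
$$(\zeta-a)^{-1}=\sum_{i<s}\big((\zeta-a_0)^{-1}a_+\big)^i(\zeta-a_0)^{-1}.$$
This is a triangular operator of bounded order, whose coefficients are smooth in $(\zeta,y)$ and rational in $\zeta$. Hence for every polynomial $f$,
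$$f(a)=\frac1{2\pi i}\oint f(\zeta)(\zeta-a)^{-1}d\zeta,$$
where the contour consists of the circles $|\zeta|=1/3$ and $|\zeta-1|=1/3$.

By Runge's theorem there are real polynomials $f_i$ that converge uniformly to $0$ on the first closed disc and to $1$ on the second. Then $f_i(a)$ and $f_i(a)^2$ converge, in the $C^\infty$ topology of coefficients, to the same triangular operator. This limit is an idempotent, and it preserves the closed space $\Q$. Thus $J'$ is admissible. By minimality $J'=J$, and Claim 1 follows.

\smallskip
We now regard $C$ as a subalgebra of $C^\infty(M)$. Some value of $c_r$ is nonzero on $J\times M$, so Claim 1 also shows that $r_s=r$.

\smallskip
\noindent{\bf Claim 2.} The algebra $C$ separates the points of $M$.
\smallskip

Consider the elements $a\in R$ with $a^{[s]}(x)=0$. By Theorem \ref{zero}(b), there is a point $y\ne x$ at which the values $a^{[s]}(y)$ form a nonzero ideal of $B_{s,y}$. This ideal is all of $B_{s,y}$ by Lemma \ref{simple}. Evaluating $c_r$ on such elements, we get a function in $C$ that vanishes at $x$ but not at $y$. Double transitivity gives Claim 2.

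\smallskip
The differentials of the functions in $C$ span a subbundle of $T^*M$, by $G$-invariance. If this subbundle were proper, all these functions would be constant along some curve, contrary to Claim 2. So $C$ separates points and tangent vectors. By compactness, finitely many of its members embed $M$ in a Euclidean space.
\end{proof}

\begin{proposition}\label{local}
There is a nonzero differential operator $C^\infty(M)\to\Vect(M)$ whose image lies in $\g$.
\end{proposition}

\begin{proof}
With the notation of Proposition \ref{embed}, put $b_i=a_i+(1-\eps)\phi_i(1-\eps)$. Then $b_i$ commutes with $\eps$, we have $b_i\eps=a_i$, and $b_i-\phi_i$ lowers the filtration.

The formal series $F(t)=e^{-t\phi_i}e^{tb_i}$ satisfies
$$F'(t)=e^{-t\phi_i}(b_i-\phi_i)e^{t\phi_i}\,F(t),\qquad F(0)=1.$$
The coefficient $e^{-t\phi_i}(b_i-\phi_i)e^{t\phi_i}$ is polynomial in $t$, because $b_i-\phi_i$ is a differential operator. It also lowers the filtration. Solving the equation by iteration, we find that $F$ is a polynomial in $t$. Therefore
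\begin{equation}\label{exp}
e^{t_1b_1}\cdots e^{t_db_d}=e^{t_1\phi_1+\dots+t_d\phi_d}\sum_\alpha t^\alpha F_\alpha,
\end{equation}
where the sum is finite, the $F_\alpha$ are differential operators, and $F_0=1$.

For a polynomial $f$ on $\R^d$, let $f(b)$ be obtained by substituting $b_1,\dots,b_d$ in this order. Comparing coefficients of $t$ in \eqref{exp} gives
$$f(b)=\sum_\alpha\big((\p^\alpha f)\circ\phi\big)F_\alpha.$$
Since $f(b)\eps=f(a)\eps\in R$, we obtain for every $A\in\Q$ that
\begin{equation}\label{calc}
\sum_\alpha\big((\p^\alpha f)\circ\phi\big)F_\alpha\eps A\in\Q.
\end{equation}
Polynomials are dense in $C^\infty(\R^d)$ and $\Q$ is closed. So \eqref{calc} holds for every smooth $f$.

Let $\pi$ be a retraction onto $M$ of a tubular neighbourhood of $\phi(M)$. For $\psi\in C^\infty(M)$, take $f=\psi\circ\pi$ near $\phi(M)$, and denote the left side of \eqref{calc} by $D_A(\psi)$. Then $D_A:C^\infty(M)\to\Q$ is a differential operator, and $D_A(1)=\eps A$.

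Choose $X\in\g$ with $X(x)\ne0$, and with $X(x)\notin\xi_x$ in type $K$. Let $A=(\ad X)^k\in\Q$. Its image in $\Gamma(E_s)$ is nonzero at $x$. The same holds for $\eps A$, because $\eps^{[s]}=1$. Thus $\eps A$ has a nonzero scalar principal symbol at $x$. By \eqref{lead} there is $Y\in\g$ with $(\eps A)Y\ne0$. The operator $\psi\mapsto D_A(\psi)Y$ has the required properties.
\end{proof}

\begin{proposition}\label{exact}
Every exact vector field belongs to $\g$.
\end{proposition}

\begin{proof}
Let $\mathcal M^j$ be the space of differential operators $C^\infty(M)\to\Vect(M)$ of order at most $j$ with image in $\g$. Let $\mathcal I$ be the span of the images of all these operators, for all $j$. It is a $G$-invariant ideal of $\g$, and it is nonzero by Proposition \ref{local}. So at every point its Taylor series generate a nonzero closed ideal of $\s$, and they realize all finite jets of $\s'$.

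\smallskip
\noindent{\bf Claim 1.} $[\fe,\mathcal I]\subseteq\mathcal I$.
\smallskip

The operators of order at most $j$ form a locally free $C^\infty(M)$-module under $D\cdot\psi=D\circ\psi$. They are thus the sections of a vector bundle. Locally, the value of $\sum_\alpha\p^\alpha\circ v_\alpha$ at $y$ is the tuple of vectors $v_\alpha(y)$. The space $\mathcal M^j$ is a $G$-invariant submodule, so its values form a subbundle. By a partition of unity, $\mathcal M^j$ consists of all sections of this subbundle.

Let $D\in\mathcal M^j$, $X\in\fe$ and $y\in M$. The value of $(\ad X)\circ D$ at $y$ depends only on a finite jet of $X$ at $y$. Some $X'\in\g$ has the same jet, and $(\ad X')\circ D\in\mathcal M^{j+1}$. Since $y$ is arbitrary, $(\ad X)\circ D\in\mathcal M^{j+1}$. This proves Claim 1.

\smallskip
Let $\mu$ be a continuous functional on $\Vect(M)$ that vanishes on $\g$, and put $\lambda(\beta)=\mu(X_\beta)$. By the Hahn--Banach theorem, the proposition reduces to the next claim.

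\smallskip
\noindent{\bf Claim 2.} $\lambda=0$.
\smallskip

We view $\lambda$ as a distributional section of $P^*\otimes|\bigwedge^nT^*M|$. For $Y\in\mathcal I$, Claim 1 gives $X_{\Lie_Y\beta}=[Y,X_\beta]\in\g$, so $\Lie_Y\lambda=0$. Finitely many fields $Y_i\in\mathcal I$ span $TM$, and $\sum\Lie_{Y_i}^2$ is elliptic. Hence $\lambda$ is smooth, and its Taylor series at every point is $\s'$-invariant. There are three cases.

{\it Case (i): types $W$ and $K$.} The grading element of $\ft_0$ acts on the fibre by a nonzero scalar, so $\lambda=0$.

{\it Case (ii): type $S$.} As an $\mathfrak{sl}_n$-module the fibre is $\bigwedge^2(\R^n)^*$. It has no invariants for $n\ge3$, so $\lambda=0$.

{\it Case (iii): type $H$.} Invariance under the constant fields shows that locally $\lambda=c\,\omega\otimes|\omega^m|$, with $\omega$ parallel and $c$ constant. Suppose that $\lambda\ne0$. The condition $c=1$ then singles out one parallel section $\omega$ near each point, so it defines a global symplectic form. For the section $\beta$ with $\langle\beta,\omega\rangle=1$ we have $X_\beta=0$, but $\lambda(\beta)=\int_M|\omega^m|\ne0$. This contradiction proves Claim 2.
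\end{proof}

An isotopy is called \emph{exact} if it is generated by a time-dependent exact vector field. In type $H$ these are the Hamiltonian isotopies. The results above combine into the following classification.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold, and let $G$ be a closed doubly transitive subgroup of $\Diff(M)$ that contains a nontrivial flow. Then one of the following holds.
\begin{itemize}
\item[(a)] $G$ is a finite-dimensional Lie group acting smoothly, and so it is one of the groups classified by Tits.
\item[(b)] $G$ contains $\Diff_0(M)$.
\item[(c)] $G$ preserves a conformal volume structure and contains all its exact isotopies.
\item[(d)] $G$ preserves a conformal symplectic structure and contains all its Hamiltonian isotopies.
\item[(e)] $G$ preserves a contact structure and contains all its contact isotopies.
\end{itemize}
Conversely, every group satisfying one of (b)--(e) is doubly transitive.
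\end{theorem}

\begin{proof}
If $\dim\s<\infty$, then (a) holds by Lemma \ref{finite}. Otherwise Propositions \ref{type} and \ref{structure} give the type and the invariant structure, and Proposition \ref{exact} gives $\fe\subseteq\g$. Each map in an exact isotopy is a $C^\infty$ limit of products of flows of exact fields, so it lies in $G$.

For the converse, exact fields with small support take arbitrary values at a given point. So all orbits on the space of pairs of distinct points are open, and this space is connected.
\end{proof}

Let $\mathcal F$ be any set of vector fields on $M$. By the Chow--Rashevskii theorem, its flows generate a doubly transitive group as soon as the Lie algebra generated by $\mathcal F$ spans $T_yM\oplus T_{y'}M$ for all $y\ne y'$.

\begin{corollary}\label{control}
Suppose that the flows of $\mathcal F$ generate a doubly transitive group, and let $G$ be its closure.
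\begin{itemize}
\item[(a)] If $\mathcal F$ generates an infinite-dimensional Lie algebra and preserves no conformal volume, conformal symplectic or contact structure, then $G=\Diff_0(M)$.
\item[(b)] If $\mathcal F$ preserves a symplectic form, then $G$ contains all Hamiltonian diffeomorphisms of that form.
\item[(c)] If $n\ge3$ and $\mathcal F$ preserves a volume form but no conformal symplectic structure, then $G$ contains all exact isotopies of that volume form.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is immediate from Theorem \ref{main}. In (b) and (c), $G$ preserves a volume form $\Omega$.

Suppose that $G$ is a Lie group. Let $\Theta(y)\in\bigwedge^n\g^*$ be the pullback of $\Omega_y$ under the evaluation map $\g\to T_yM$. The map $\Theta$ is equivariant and has compact image. So $G$ acts on the span of this image by a bounded group, and preserves a Euclidean norm on it. By double transitivity $|\Theta(y)-\Theta(y')|$ is constant for $y\ne y'$, and by continuity it is zero. The kernel $\{X\in\g\mid X(y)=0\}$ of $\Theta(y)$ is then independent of $y$, so it is zero. Hence $\dim G=n$, whereas double transitivity requires $\dim G\ge2n$. Thus $G$ is not a Lie group.

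Since $\ft_0$ acts on $T_xM$ with trace zero, the type is $S$ or $H$. In (b) we have $\ft_0\subseteq\mathfrak{sp}_n$, so the type is $H$. In (c) the type is $S$ by assumption. By the uniqueness in Proposition \ref{structure}, the invariant structure is the one defined by the given form. Theorem \ref{main} now gives (b) and (c).
\end{proof}

\begin{thebibliography}{DGYZ}

\bibitem[AC]{AC} A. Agrachev, M. Caponigro, Controllability on the group of diffeomorphisms, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 2503--2509.

\bibitem[AS]{AS} A. Agrachev, A. Sarychev, Control in the spaces of ensembles of points, SIAM J. Control Optim. 58 (2020), 1579--1596.

\bibitem[Ca]{Ca} \'E. Cartan, Les groupes de transformations continus, infinis, simples, Ann. Sci. \'Ecole Norm. Sup. 26 (1909), 93--161.

\bibitem[DGYZ]{DGYZ} B. F. Dubsky, X. Guo, Y. Yao, K. Zhao, Simple modules over the Lie algebras of divergence zero vector fields on a torus, Forum Math. 31 (2019).

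\bibitem[FKK]{FKK} B. Feigin, A. Kanel-Belov, A. Khoroshkin, On Noetherianity of tensor modules and homology of subalgebras of vector fields, arXiv:2211.08510.

\bibitem[Fo]{Fo} E. Formanek, Central polynomials for matrix rings, J. Algebra 23 (1972), 129--132.

\bibitem[Gh]{Gh} \'E. Ghys, Groups acting on the circle, Enseign. Math. 47 (2001), 329--407.

\bibitem[GM]{GM} J. Giblin, V. Markovic, Classification of continuously transitive circle groups, Geom. Topol. 10 (2006), 1319--1346.

\bibitem[Gr]{Gr} M. Gromov, Partial Differential Relations, Springer, 1986.

\bibitem[Gu]{Gu} V. Guillemin, Infinite dimensional primitive Lie algebras, J. Differential Geom. 4 (1970), 257--282.

\bibitem[KN]{KN} G. Kempf, L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[Kr]{Kr} L. Kramer, Two-transitive Lie groups, J. Reine Angew. Math. 563 (2003), 83--113.

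\bibitem[KT]{KT} F. Kwakkel, F. Tal, Homogeneous transformation groups of the sphere, preprint, 2013.

\bibitem[LT]{LT} U. Lakatos, F. Tal, Proper extensions of the 2-sphere's conformal group present entropy and are 4-transitive, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem[Lu]{Lu} D. Luna, Adh\'erences d'orbite et invariants, Invent. Math. 29 (1975), 231--238.

\bibitem[MT]{MT} T. Morimoto, N. Tanaka, The classification of the real primitive infinite Lie algebras, J. Math. Kyoto Univ. 10 (1970), 207--243.

\bibitem[Om]{Om} H. Omori, Infinite Dimensional Lie Transformation Groups, Lecture Notes in Math. 427, Springer, 1974.

\bibitem[Ra]{Ra} Yu. P. Razmyslov, Identities of Algebras and Their Representations, Transl. Math. Monogr. 138, Amer. Math. Soc., 1994.

\bibitem[Sh]{Sh} S. Shnider, The classification of real primitive infinite Lie algebras, J. Differential Geom. 4 (1970), 81--89.

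\bibitem[SS]{SS} I. M. Singer, S. Sternberg, The infinite groups of Lie and Cartan, I, J. Analyse Math. 15 (1965), 1--114.

\bibitem[Ti]{Ti} J. Tits, Sur certaines classes d'espaces homog\`enes de groupes de Lie, Acad. Roy. Belg. Cl. Sci. M\'em. Coll. 29 (1955).

\end{thebibliography}
\end{document}
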